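\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cW}{{\cal W}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\ls}{\lesssim}
\newcommand{\loc}{{\rm loc}}
\newcommand{\one}{{\bf 1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large\bf On soliton resolution for generic\medskip\\
relativistic Ginzburg--Landau equations}
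\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We consider the equation $\psi_{tt}=\psi_{xx}-U'(\psi)$ on the line, where $U$ is a smooth nonnegative potential with finitely many nondegenerate vacua. For $U$ in a dense $G_\delta$ set, we prove that \emph{every} finite energy solution splits, as $t\to\infty$, into finitely many kinks and antikinks with limiting velocities and a remainder which tends to zero uniformly in $x$. The data need not be small, symmetric or localized. The potential need not be flat at the vacua, and no spectral condition is imposed. The proof rests on the almost convexity of a potential for the energy-momentum tensor, on the smoothness of nonradiating solutions, and on the emission of singularities by level curves of the field.
\end{abstract}

\section{Introduction}

A real scalar field on the line with several ground states is the simplest relativistic theory with particle-like solutions. Its energy is
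\begin{equation}\label{Ham}
E=\int_\R e\,dx,\qquad e=\tfrac12\psi_t^2+\tfrac12\psi_x^2+U(\psi),
\end{equation}
and the field $\psi(x,t)$ obeys the equation
\begin{equation}\label{e}
\psi_{tt}=\psi_{xx}-U'(\psi),\qquad x\in\R .
\end{equation}
We fix a finite nonempty set $\cV\subset\R$ of \emph{vacua}, and consider the following potentials.
\medskip

\noindent{\bf Condition U.} {\it $U\in C^4(\R)$, $U>0$ outside $\cV$, $U(a)=0<U''(a)$ for $a\in\cV$, and
$\int_0^{\infty}\sqrt U=\int_{-\infty}^0\sqrt U=\infty$.}
\medskip

The standard examples are $(\psi^2-1)^2/4$ and $\psi^2(\psi^2-1)^2$. The static solutions of finite energy are the vacua and the \emph{kinks}, that is, the strictly monotone solutions of $H'=\pm\sqrt{2U(H)}$ which join two adjacent vacua. We use the word kink for both signs. Lorentz transformations give the solitons
\begin{equation}\label{sol}
H(\ga(x-vt-q)),\qquad |v|<1,\quad \ga=(1-v^2)^{-1/2}.
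\end{equation}

Kopylova and Komech \cite{KK1} proved the asymptotic stability of these solitons for double well potentials which are quadratic at the vacua up to order $14$, provided the kink has neither internal modes nor a resonance. They presented this as the perturbative case of a general expectation: an arbitrary finite energy solution should break up into finitely many solitons and radiation. This conjecture is supported by the numerical experiments of \cite{KMV}, and it is part of a general conjecture on attractors of \emph{generic} Hamiltonian equations \cite{KKs}. Some potentials must be excluded. Indeed, if $U=1-\cos(\psi-a)$ near one vacuum $a$, then the small sine-Gordon breathers solve (\ref{e}).

We prove the decomposition into solitons for generic potentials. For $U$ in a dense $G_\delta$ set of smooth potentials, every finite energy solution satisfies
\begin{equation}\label{Si}
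\sup_{x\in\R}\Big|\psi(x,t)-a_0-\sum_{j=1}^N\big[H_j(\ga_j(x-q_j(t)))-H_j(-\infty)\big]\Big|\to0,\qquad t\to\infty,
\end{equation}
where $a_0\in\cV$, $\dot q_j(t)\to v_j\in(-1,1)$ and $q_{j+1}(t)-q_j(t)\to\infty$. The same holds generically among the potentials which satisfy the flatness condition of \cite{KK1}.

The result has two limitations. First, the Baire argument does not decide whether a given potential, such as the quartic one, is exceptional. For an individual potential we only reduce (\ref{Si}) to the classification of nonradiating solutions. Second, we do not assert that the remainder is a free Klein--Gordon wave. Without flatness this fails in general even for small localized data, because of a logarithmic phase correction \cite{De}.
\medskip

The closest earlier results fall into four groups.
\medskip\\
$\bullet$ {\it Perturbations of one kink.} Orbital stability was proved in \cite{HPW}, and asymptotic stability for flat potentials in \cite{KK1,KK2}. Local asymptotic stability in the energy space is known for odd perturbations in the quartic model \cite{KMM}, and for moving kinks under repulsivity conditions, without an internal mode \cite{KMMV} or with one \cite{CLY}. For dispersive asymptotics with localized data see \cite{GP,CL,CDKP}. All these works concern small perturbations.
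\medskip\\
$\bullet$ {\it Several kinks and large data in one dimension.} Clusters of slow kinks without radiation are classified in \cite{JL}. Resolution into solitons is known for the integrable sine-Gordon equation with generic localized data \cite{CLL}, and for a damped Klein--Gordon equation \cite{CMY}.
\medskip\\
$\bullet$ {\it Other Hamiltonian equations.} Global attraction was established for wave equations with a spatially localized nonlinearity \cite{K99} and for a wave field coupled to a particle \cite{KS}; see the survey \cite{KKs}. For energy critical wave equations we refer to \cite{DKM,JL2}, and for Schr\"odinger equations in high dimension to the attractor theorem of \cite{Tao}. In these problems a free wave can be split off from the solution.
\medskip\\
$\bullet$ {\it Breathers.} The sine-Gordon breather family is destroyed by most analytic perturbations \cite{Den}, and small single-bump breathers are absent for generic odd analytic nonlinearities \cite{GGSZ}.
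\medskip

We know of no earlier nonintegrable equation (\ref{e}) with kinks for which (\ref{Si}) was proved for all finite energy data.

As in \cite{K99}, we classify the omega-limit trajectories, and we use $x$ as an evolution variable. The classification takes four steps.
\medskip\\
I. The energy-momentum tensor is given by the Hessian of one function $A(x,t)$, the Airy stress function of plane elasticity (cf.\ \cite{Se}). The pressure has no sign, so $A$ is not convex. We show that $A$ is convex up to an error $h^{5/6}$ at scale $h$, by combining a virial estimate with the sup-convolution of viscosity theory \cite{CIL}. As a consequence, all the energy of an omega-limit trajectory travels at one velocity. We call such solutions nonradiating.
\medskip\\
II. Nonradiating solutions are smooth in the far zone, although they have no a priori rate of decay. The tools are Shatah's normal form \cite{Sh}, Kato smoothness \cite{Ka}, and an interaction identity in the spirit of \cite{PV,IT}.
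\medskip\\
III. Suppose that $U$ has a weak singularity at a level $c$. If the curve $\psi=c$ touches a characteristic, it emits a singularity to infinity, which contradicts II. For suitable singular potentials this forces $|\psi_t|\le|\psi_x|$ away from the vacua.
\medskip\\
IV. A nonradiating solution with $|\psi_t|\le|\psi_x|$ is a soliton or a vacuum. Compactness and the Baire theorem carry the conclusion over to generic smooth potentials.
\medskip

The theorems are stated in Section \ref{s2}. Sections \ref{s3} and \ref{s4} contain step I, and Sections \ref{s5}--\ref{s7} contain steps II--IV. The Baire argument is in Section \ref{s8}, and (\ref{Si}) is derived in Section \ref{s9}. The virial estimate is proved in the Appendix.

\section{Main results}\label{s2}

\subsection{Existence of dynamics}

We collect some standard facts, valid under Condition {\bf U}. Finite energy data give a unique global solution with $(\psi,\psi_t)\in C(\R,H^1_\loc\oplus L^2_\loc)$, and $E$ is conserved. The word \emph{solution} always refers to such a function. Since $\sqrt{2U(\psi)}\,|\psi_x|\le e$, the limits $a_\pm=\psi(\pm\infty,t)\in\cV$ exist, and $\sup|\psi|$ is bounded in terms of $E$ and $U$. The limits do not depend on $t$. We have the conservation laws
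\begin{equation}\label{cons}
e_t=(\psi_t\psi_x)_x,\qquad(\psi_t\psi_x)_t=(e-2U(\psi))_x
\end{equation}
and the local energy inequality
\begin{equation}\label{fs}
\int_{x_1}^{x_2}e(x,t)\,dx\le\int_{x_1-|t-t'|}^{x_2+|t-t'|}e(x,t')\,dx .
\end{equation}
In the null coordinates $r=(x-t)/2$, $s=(x+t)/2$ the equation reads
\begin{equation}\label{null}
\psi_{rs}=U'(\psi),\qquad\psi_r=\psi_x-\psi_t,\quad\psi_s=\psi_x+\psi_t .
\end{equation}
Integration along characteristics gives $L^2_\loc$ traces of $\nabla\psi$ on every non-null line, and
\begin{equation}\label{trace}
\sup_{x,t}\int_t^{t+1}|\nabla\psi(x,t')|^2dt'<\infty .
\end{equation}
For $x\le L$, the d'Alembert formula with $x$ and $t$ interchanged is
\begin{equation}\label{dal}
\psi(x,t)=\psi^L(x,t)+\frac12\int_x^L\int_{|t'-t|\le y-x}U'(\psi(y,t'))\,dt'dy,
\end{equation}
where $\psi^L$ is the free massless wave with the same Cauchy data as $\psi$ on the line $x=L$.

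\subsection{Generic potentials and main theorem}

Let $\cU$ be the set of $C^\infty$ potentials satisfying Condition {\bf U}, with the topology of $C^\infty_\loc(\R)$. It is a $G_\delta$ subset of the Fr\'echet space $\{U\in C^\infty: U=U'=0\text{ on }\cV\}$, so it is completely metrizable.

\begin{definition}
A \emph{class} is a closed subset $\cU_0\subset\cU$ such that $U+g\in\cU_0$ whenever $U\in\cU_0$ and $0\le g\in C_0^\infty(\R\setminus\cV)$.
\end{definition}

The space $\cU$ itself is a class. For $\cV=\{\pm a\}$, so is the set of $U\in\cU$ with $U=\frac{m^2}2(\psi\mp a)^2+O(|\psi\mp a|^{14})$, which is the flatness condition of \cite{KK1}.

\begin{theorem}\label{main}
Every class contains a dense $G_\delta$ set of potentials with the following property. For every solution $\psi$ there exist $N\ge0$, vacua $a_0,\dots,a_N$, kinks $H_j$ from $a_{j-1}$ to $a_j$, velocities $-1<v_1\le\dots\le v_N<1$ and smooth functions $q_j(t)$ such that
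\begin{equation}\label{S}
\psi(x,t)=a_0+\sum_{j=1}^N\big[H_j(\ga_j(x-q_j(t)))-a_{j-1}\big]+\rho(x,t),\qquad\ga_j=(1-v_j^2)^{-1/2},
\end{equation}
and the following holds as $t\to\infty$:\\
i) $\dot q_j(t)\to v_j$ and $q_{j+1}(t)-q_j(t)\to\infty$;\\
ii) $(\rho,\rho_t)$ is bounded in $H^1\oplus L^2$, and $\Vert\rho(\cdot,t)\Vert_{L^p(\R)}\to0$ for $2<p\le\infty$;\\
iii) $\displaystyle\sup_{|y|\le ct}\int_y^{y+1}(\rho_t^2+\rho_x^2)\,dx\to0$ for every $c<1$.
\end{theorem}

Time reversal gives the same statement for $t\to-\infty$. Two special cases illustrate the theorem. For a generic single well, every solution tends uniformly to the vacuum. For a generic double well, a solution with $a_-\ne a_+$ and with energy less than three kink masses relaxes to exactly one moving kink.

\begin{definition}
A solution is \emph{nonradiating with velocity} $v\in(-1,1)$ if for every $\ve>0$
$$
\int_{|x-vt|>\ve|t|}e(x,t)\,dx\to0\qquad\text{as } t\to+\infty\text{ and as }t\to-\infty .
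$$
For $v=0$ we say that it is nonradiating \emph{at rest}.
\end{definition}

Theorem \ref{main} follows from the next two results. The first holds for all potentials.

\begin{theorem}\label{omega}
Let Condition {\bf U} hold, let $\psi$ be a solution, and let $t_j\to\infty$, $x_j/t_j\to v\in[-\infty,\infty]$. Then a subsequence of $\psi(x_j+\cdot,t_j+\cdot)$ converges locally uniformly to a solution. If $|v|\ge1$, the limit is a vacuum. If $|v|<1$, the limit is nonradiating with velocity $v$, and the convergence holds in $H^1_\loc\oplus L^2_\loc$ at each time.
\end{theorem}

\begin{theorem}\label{rigid}
Every class contains a dense $G_\delta$ set of potentials for which the only nonradiating solutions are the vacua and the solitons (\ref{sol}).
\end{theorem}

\section{Stress function}\label{s3}

\subsection{Definition and virial estimate}

By (\ref{cons}) there is a function $A\in C^1(\R^2)$ with $A(0,0)=0$ and
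$$
A_x=\int_{-\infty}^xe\,dy,\qquad A_t=\int_{-\infty}^x\psi_t\psi_x\,dy .
$$
We call it the \emph{stress function} of $\psi$. It satisfies
\begin{gather}
|A_t|\le A_x\le E,\qquad A_{xx}=e,\qquad A_{xt}=\psi_t\psi_x,\qquad A_{tt}=e-2U(\psi),\label{A1}\\
A_{rr}=\psi_r^2,\qquad A_{ss}=\psi_s^2,\qquad A_{rs}=2U(\psi).\label{A2}
\end{gather}
Thus $A$ is a scalar under Lorentz transformations. In particular, the transform of $\psi$ with velocity $v$ is a solution of energy at most $2\ga E$, because $0\le\ga(A_x+vA_t)\le2\ga E$. Further, $A$ is convex along null and spacelike lines, since for $|\kappa|\le1$
\begin{equation}\label{spc}
(\partial_x+\kappa\partial_t)^2A=\tfrac12(\psi_x+\kappa\psi_t)^2+\tfrac12(\psi_t+\kappa\psi_x)^2+(1-\kappa^2)U(\psi)\ge0 .
\end{equation}
The pressure $A_{tt}$ has no sign, but it is almost positive on average where the energy is small.

In this section the constants depend only on $U$ and $\sup|\psi|$, unless dependence on $E$ is displayed. They are uniform along sequences $U_j\to U$ in $C^4_\loc$ and solutions of bounded energy. Fix an even $\eta_0\in C_0^\infty(-1,1)$ with $0\le\eta_0\le1$ and $\eta_0=1$ on $[-\frac12,\frac12]$. The next lemma is proved in the Appendix.

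\begin{lemma}\label{vir}
There exist $M_0,\ell_0,C>0$ with the following property. Let $T\ge\ell\ge\ell_0$, and let $\int_{|x|\le2\ell}e(x,t)\,dx\le M\le M_0$ for $|t|\le2T$. Then for $\eta=\eta_0(x/\ell)\eta_0(t/T)$
\begin{equation}\label{vi}
\iint\eta^2A_{tt}\ge\frac12\iint\eta^2\psi_x^2-CT(M^3+M\ell^{-2}).
\end{equation}
\end{lemma}

\subsection{Almost convexity}

We increase $\ell_0$ so that $\ell_0\ge1$ and $40/\ell_0\le M_0$.

\begin{lemma}\label{supc}
Let $\ell\ge\ell_0$, let $Q(x)$ be a polynomial with $Q''=\ell^{-2}$, and put
$$
b(t)=\max_x\,[A(x,t)-Q(x)].
$$
Then there is a function $B$ such that $|B-b|\le2E\ell$ and $B(t)+C\ell^{-4}t^2$ is convex.
\end{lemma}

\begin{proof}
Let $A^\ell$ and $e^\ell$ be the convolutions of $A$ and $e$ with the probability density proportional to $\eta_0^2(x/\ell)\eta_0^2(t/\ell)$. Put $B(t)=\max_x[A^\ell(x,t)-Q(x)]$. Then $B$ is continuous and $|B-b|\le2E\ell$.

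Let the maximum at time $t_0$ be attained at $x_0$. For $h=20\ell$,
$$
\int(h-|y|)_+\,e^\ell(x_0+y,t_0)\,dy=A^\ell(x_0+h,t_0)+A^\ell(x_0-h,t_0)-2A^\ell(x_0,t_0)\le h^2\ell^{-2}=400 .
$$
Hence at some time $t'$ with $|t'-t_0|\le\ell$ the energy in $|x-x_0|\le9\ell$ is at most $40/\ell$. By (\ref{fs}), Lemma \ref{vir} applies around $(x_0,t_0)$ with $T=\ell$ and $M=40/\ell$. It gives $A^\ell_{tt}(x_0,t_0)\ge-C\ell^{-4}$.

The smooth function $A^\ell(x_0,t)-Q(x_0)$ touches $B$ from below at $t_0$. So $B+C\ell^{-4}t^2$ is touched from below at every point by a function with positive second derivative there. Therefore it is convex.
\end{proof}

\begin{pro}\label{conv}
For $z,\zeta\in\R^2$ and $0\le\theta\le1$,
\begin{equation}\label{ac}
A(z+\theta\zeta)\le(1-\theta)A(z)+\theta A(z+\zeta)+C(E)(1+|\zeta|)^{5/6}.
\end{equation}
If $\zeta$ is parallel to the $t$-axis, the last term can be replaced by $C(1+E)^2(1+|\zeta|)^{2/3}$.
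\end{pro}

\begin{proof}
Let $z=(x_0,t_0)$ and $\zeta=(0,h)$. For $Q=(x-x_0)^2/(2\ell^2)$ we have $0\le b(t)-A(x_0,t)\le E^2\ell^2/2$ by (\ref{A1}). By Lemma \ref{supc}, the error in the convexity inequality is at most $E^2\ell^2/2+4E\ell+C\ell^{-4}h^2$. The choice $\ell=\ell_0+|h|^{1/3}$ proves the last assertion.

Now let $\zeta=h(v,1)$ with $|v|<1$. In the frame moving with velocity $v$ the first part bounds the error by $C(E)\ga^2(1+|h|)^{2/3}$. On the other hand, the segment lies within distance $|h|(1-|v|)\le|h|\ga^{-2}$ of a null segment, on which $A$ is convex. So the error is also at most $2E|h|\ga^{-2}$. The geometric mean of these two bounds gives (\ref{ac}). For the other directions use (\ref{spc}).
\end{proof}

\begin{cor}\label{slope}
The limit $A_\infty(\zeta)=\lim_{h\to\infty}A(h\zeta)/h$ exists locally uniformly and is convex. For $|\zeta|=1$ and $1\le h\le h'\le\infty$,
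\begin{equation}\label{sl}
\frac{A(z+h\zeta)-A(z)}h\le\frac{A(z+h'\zeta)-A(z)}{h'}+C(E)h^{-1/6},
\end{equation}
where the quotient for $h'=\infty$ means $A_\infty(\zeta)$. For $\zeta=(0,\pm1)$ the error is $C(E)h^{-1/3}$.
\end{cor}

\begin{proof}
For $h'\le2h$ this is Proposition \ref{conv}. For larger finite $h'$ we sum a geometric series. Taking the lower limit in $h'$ and then the upper limit in $h$, we see that the limit exists. It is locally uniform and independent of $z$ because $A$ is Lipschitz. It is convex by (\ref{ac}).
\end{proof}

Since $A$ is convex in $x$, the corollary implies that
\begin{equation}\label{av}
\int_{-\infty}^{yt}e(x,\pm t)\,dx\to\partial_yA_\infty(y,\pm1),\qquad t\to\infty,
\end{equation}
at every point $y$ where the derivative exists.

\section{Omega-limit trajectories}\label{s4}

\begin{lemma}\label{nr}
Let $|v|<1$ and $\zeta=(v,1)$. A solution is nonradiating with velocity $v$ if and only if $A_\infty(\zeta)+A_\infty(-\zeta)=0$. A nonradiating solution at rest satisfies
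\begin{equation}\label{hol}
|A(x,t+h)-A(x,t)|\le C(E)(1+|h|)^{2/3},
\end{equation}
and for every $\ve>0$
\begin{equation}\label{far}
\sup\{|\psi(x,t)-a_\pm|:\ \pm x\ge R+\ve|t|\}\to0,\qquad R\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{fs}) and (\ref{A1}), $A_\infty=0$ for $x\le-|t|$, and $A_\infty\ge0$ everywhere. If $\psi$ is nonradiating, then (\ref{av}) gives $A_\infty(\pm\zeta)=0$.

Conversely, if the sum vanishes, then both terms vanish. So (\ref{sl}) gives $|A(z+h\zeta)-A(z)|\le C(1+|h|)^{5/6}$ for all $z$ and $h$, and it gives (\ref{hol}) if $v=0$. Hence
$$
A_\infty(x,t)=A_\infty(x-vt,0)=E\,(x-vt)_+ ,
$$
and $\psi$ is nonradiating by (\ref{av}).

For $v=0$, the energy in $\pm x\ge R+\ve|t|$ tends to zero as $R\to\infty$, uniformly in $t$. This follows from the definition for large $|t|$ and from (\ref{fs}) for bounded $t$. It implies (\ref{far}).
\end{proof}

By this criterion, a nonradiating solution with velocity $v$ is the Lorentz transform of a nonradiating solution at rest.

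\begin{lemma}\label{comp}
Let $U_j\to U$ in $C^4_\loc$, where all potentials satisfy Condition {\bf U}. Let $\psi_j$ be solutions for $U_j$ with energies at most $E$ and stress functions $A_j$. Suppose that for some unit vectors $\zeta_j\to\zeta$
\begin{equation}\label{hyp}
\limsup_{j\to\infty}\,[A_j(h\zeta_j)+A_j(-h\zeta_j)]\le Ch^{5/6},\qquad h\ge1 .
\end{equation}
Then a subsequence converges locally uniformly to a solution $\psi$ for $U$ with energy at most $E$. If $\zeta$ is null or spacelike, $\psi$ is a vacuum. If $\zeta$ is parallel to $(v,1)$ with $|v|<1$, then $\psi$ is nonradiating with velocity $v$, and the convergence holds in $H^1_\loc\oplus L^2_\loc$ at each time.
\end{lemma}

\begin{proof}
The $\psi_j$ are uniformly bounded and uniformly H\"older continuous, and the $A_j$ are uniformly Lipschitz. So along a subsequence $\psi_j\to\psi$ and $A_j\to\tilde A$ locally uniformly, and $\nabla\psi_j\to\nabla\psi$ weakly at each time. The limit $\psi$ is a solution with energy at most $E$. Let $A$ be its stress function. By (\ref{A2}) and weak lower semicontinuity,
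$$
\tilde A_{rs}=A_{rs},\qquad\tilde A_{rr}\ge A_{rr},\qquad\tilde A_{ss}\ge A_{ss}.
$$
Hence $\tilde A=A+g_1(r)+g_2(s)$ with convex Lipschitz functions $g_1$ and $g_2$.

For each of the three summands $F$, the limit of $[F(h\zeta)+F(-h\zeta)]/h$ as $h\to\infty$ exists and is nonnegative. By (\ref{hyp}) all three limits vanish.

Let $\zeta$ be timelike. Then $\psi$ is nonradiating by Lemma \ref{nr}. Both null components of $\zeta$ are nonzero, so $g_1$ and $g_2$ are affine. By convexity in $x$ we have $\partial_xA_j\to\tilde A_x$ pointwise. Thus the energy of $\psi_j$ on any bounded interval converges to that of $\psi$, at each time. This gives the strong convergence.

Let $\zeta$ be null or spacelike. Then $A$ is convex on each line parallel to $\zeta$ and has equal slopes at its two ends. So the expression (\ref{spc}) vanishes. If $|\kappa|<1$, then $U(\psi)=0$. If $|\kappa|=1$, then $U'(\psi)=0$ by (\ref{null}). Hence $U(\psi)$ is independent of $x$, and it vanishes because the energy is finite.
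\end{proof}

\begin{proof}[Proof of Theorem \ref{omega}]
Put $z_j=(x_j,t_j)$ and $\zeta_j=z_j/|z_j|$. The stress function of $\psi(z_j+\cdot)$ is $A_j=A(z_j+\cdot)-A(z_j)$. Apply (\ref{sl}) at $z_j$ twice: in the direction $\zeta_j$ with $h'=\infty$, and in the direction $-\zeta_j$ with $h'=|z_j|$. For large $j$ we obtain
$$
A_j(h\zeta_j)+A_j(-h\zeta_j)\le h\Big(A_\infty(\zeta_j)-\frac{A(z_j)}{|z_j|}\Big)+Ch^{5/6}.
$$
The bracket tends to zero, so Lemma \ref{comp} applies.
\end{proof}

\section{Smoothness of nonradiating solutions}\label{s5}

\begin{pro}\label{smooth}
Let $U$ satisfy Condition {\bf U} and be $C^\infty$ near $\cV$. Let $\psi$ be nonradiating at rest. Then for every $K$ there exists $R$ such that $\psi$ is of class $C^K$ in the region $|x|>R+|t|/2$.
\end{pro}

By reflection it suffices to treat the wedge $W_R=\{x\ge R+|t|/2\}$. We rescale $(x,t)$ so that $U''(a_+)=1$, and put $w=\psi-a_+$ and $Y=(w,w_t,w_x)$. Then in the whole plane
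\begin{equation}\label{w}
w_{xx}=w_{tt}+w+f,\qquad f=f(w)=\alpha w^2+f_3(w),\qquad|f_3'(w)|\ls w^2 .
\end{equation}
By (\ref{far}), $w$ is small in $W_R$ for large $R$. In this section the constants may depend on $\psi$.

\subsection{A strip with small flux}

\begin{lemma}\label{cell}
Let $R$ and $T$ be large, $(x_0,t_0)\in W_R$, and $\ell=T^{3/4}$. There exists $x_*\in[x_0+T,x_0+2T]$ such that on $\Omega=\{|x-x_*|\le\ell/2,\ |t-t_0|\le10T\}$
\begin{equation}\label{ce}
\iint_\Omega w_x^2\ls T^{1/4},\qquad\iint_\Omega w^2\ls T^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
We count time from $t_0$.

{\it Step i)} Apply Lemma \ref{supc} with a scale $\ell_1$ comparable to $T^{1/2}$. By (\ref{hol}), $|B(t\pm\ell_1^3)-B(t)|\ls\ell_1^2$. Since $B+C\ell_1^{-4}t^2$ is convex, it follows that $|B'|\ls1/\ell_1$. Hence
\begin{equation}\label{bb}
|b(t)-b(0)|\ls T^{1/2},\qquad|t|\le40T .
\end{equation}

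{\it Step ii)} By the Hardy--Littlewood maximal inequality, there is $x_*\in[x_0+T,x_0+2T]$ such that $\int_{|x-x_*|\le h}e(x,0)\,dx\le C_0h/T$ for all $h>0$. Let $\hat A$ be $A$ minus the affine function of $x$ which is tangent to $A(\cdot,0)$ at $x_*$. Then
$$
0\le\hat A(x,0)\le Q(x):=C_0(x-x_*)^2/T .
$$
By (\ref{bb}), for $|t|\le40T$
$$
\max_x(\hat A-Q)\le CT^{1/2},\qquad\max_x(\hat A-2Q)\ge-CT^{1/2}.
$$
Let the second maximum be attained at $y(t)$. Then $Q(y(t))\le2CT^{1/2}$, so $|y(t)-x_*|\ls\ell$. Also $\hat A(y(t),t)\ge-CT^{1/2}$. By convexity,
$$
\hat A(x,t)\ge2\hat A(y(t),t)-\hat A(2y(t)-x,t).
$$
Together with the upper bound $\hat A\le Q+CT^{1/2}$ this gives
$$
|\hat A(x,t)|\ls T^{1/2},\qquad|x-x_*|\le3\ell,\quad|t|\le40T .
$$
By convexity again, the energy in $|x-x_*|\le2\ell$ at these times is at most $M=CT^{1/2}/\ell=CT^{-1/4}$. So $\psi$ stays near one vacuum there, and this vacuum is $a_+$ because the centre of $\Omega$ lies in $W_R$. The second bound in (\ref{ce}) follows.

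{\it Step iii)} Lemma \ref{vir}, centred at $x_*$ and with time scale $20T$, gives
$$
\iint_\Omega w_x^2\ls\Big|\iint(\eta^2)_{tt}\,\hat A\Big|+T(M^3+M\ell^{-2})\ls T^{-1}\ell\,T^{1/2}+T^{1/4}\ls T^{1/4}.\qedhere
$$
\end{proof}

Fix a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$, such that $|\chi_0'|\le C_\delta\chi_0^{1-\delta}$ for every $\delta\in(0,1)$. The usual cutoff built from $\exp(-1/x)$ has this property. Put
$$
\chi(x)=\chi_0((x-x_*)/\ell),\qquad F_0=2\chi'w_x+\chi''w .
$$
By (\ref{ce}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{F0}
\Vert F_0\Vert_{L^1_xL^2_t(\Omega)}+\Vert\chi'w\Vert_{L^2(\Omega)}\ls T^{-1/4}.
\end{equation}

\subsection{Evolution in the space variable}

All Fourier multipliers act in $t$. Let $D=-i\partial_t$. For dyadic $\nu$, let $P_{\le\nu}=\eta_0(D/2\nu)$ and $P_\nu=P_{\le\nu}-P_{\le\nu/2}$. Thus the symbol of $P_\nu$ is supported in $\nu/2\le|\tau|\le2\nu$.

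We write $\av{u}_\nu$ for any convolution $|u|*\sigma$ with a positive measure $\sigma$ on $\R^2$ such that $\int(1+\nu|z|)^nd\sigma\le C_n$ for all $n$. The measure may change from one occurrence to the next. We have
\begin{equation}\label{low}
|P_{\le\nu}Y|\ls\nu^{1/2},\qquad|P_{\le\nu}Y|\ls\nu\av{w}_\nu .
\end{equation}
The first bound follows from (\ref{trace}). The second is clear for $w$ and $w_t$. For $w_x$, put $g=P_{\le\nu}w$. Then $|g_{xx}|\ls\nu^2\av w_\nu$ by (\ref{w}), and
$$
|g_x(x,t)|\ls\int_0^{1/\nu}(\nu^2|g|+|g_{xx}|)(x+y,t)\,dy .
$$
Apart from this one, all our averages are in $t$ only, so they commute with multiplication by $\chi$.

Consider the following statement.
\medskip\\
{\bf H}$(p)$. {\it There exist $R$ and $C$ such that, for every dyadic $\lam\ge1$ and every rectangle $[x_0,x_0+1]\times I\subset W_R$ with $|I|\le\lam^p$,}
$$
\Vert P_\lam Y\Vert_{L^2([x_0,x_0+1]\times I)}\le C\lam^{-p/4}.
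$$
We will prove {\bf H}$(4/5)$, and that {\bf H}$(p)$ implies {\bf H}$(p+1/4)$. This yields Proposition \ref{smooth}. Indeed, {\bf H}$(p)$ gives $\partial_t^jY\in L^2_\loc$ in the wedge for $j<p/4$, and the derivatives in $x$ are recovered from (\ref{w}). By (\ref{trace}), only large $\lam$ need to be considered.

Fix a rectangle $[x_0,x_0+1]\times I\subset W_R$ with $|I|\le T$, a point $t_0\in I$, and the corresponding cutoff $\chi$. Define the trapezia
$$
\Ga_d=\{x_0-d\le x\le x_0+3T+d,\quad{\rm dist}(t,I)\le2(x-x_0)+3d\},\qquad d=0,1,\dots
$$
Then $\Ga_{d+1}$ contains the unit neighbourhood of $\Ga_d$, and $\Ga_d\subset W_{R-2d}\cap\{|t-t_0|\le10T\}$ for $T\ge2d$. At each step of the induction $d$ stays below a bound depending only on $p$. We take $R$ and $T$ large compared with this bound.

We call a quantity \emph{negligible} if it is $O(T^{-n})$ for every $n$. All the frequencies used below exceed a fixed positive power of $T$. So the part of any measure $\sigma$ outside the unit disc gives a negligible contribution. Negligible terms are omitted from the formulas.

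Let $k(\tau)=\tau\sqrt{1-\tau^{-2}}$ and $k=k(D)$. Define
$$
S^\pm_\lam(x)=\exp(\pm ixk)\tilde P_\lam ,
$$
where $\tilde P_\lam$ is a cutoff at scale $\lam$ with values in $[0,1]$, equal to $1$ on the support of $P_\lam$ and supported in $\lam/4\le|\tau|\le4\lam$. On this set $1\le k'\le3/2$ and $|k''|\approx\lam^{-3}$. By van der Corput's lemma, the kernel of $S^\pm_\lam(x)S^\pm_\lam(y)^*$ is $O(\lam^{3/2}|x-y|^{-1/2})$. The $TT^*$ argument gives the Strichartz estimate
\begin{equation}\label{str}
\Vert S^\pm_\lam\vp_0\Vert_{L^4_xL^\infty_t}\ls\lam^{3/4}\Vert\vp_0\Vert_{L^2}.
\end{equation}
By nonstationary phase, the same kernel is $O(\lam(\lam|t|)^{-n})$ for $|t|\ge2|x-y|+1$. Put
$$
\cG F(x)=-\int_x^\infty S^\pm_\lam(x)S^\pm_\lam(y)^*F(y)\,dy .
$$
Suppose that $u$ has its frequencies in the support of $P_\lam$, vanishes for $x\ge x_0+3T$, and solves $(\partial_x\mp ik)u=F$, where $u$ and $F$ are bounded by a power of $\lam$. Then $u=\cG F$, and by the kernel bound
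\begin{equation}\label{duh}
u=\cG(\one_{\Ga_{d+1}}F)\qquad\text{on }\Ga_d .
\end{equation}

By (\ref{w}), the functions $u^\pm=P_\lam\big((\chi w)_x\pm ik\chi w\big)$ satisfy
\begin{equation}\label{u}
(\partial_x\mp ik)u^\pm=P_\lam(F_0+\chi f),\qquad|\chi P_\lam Y|\ls\av{u^+}_\lam+\av{u^-}_\lam+\av{\chi'w}_\lam .
\end{equation}

\begin{proof}[Proof of {\bf H}$(4/5)$]
Take $T=\lam^{4/5}$. We have $|P_\lam f|\ls\lam^{-1}\av{w_t}_\lam$. Energy conservation gives $\Vert w_t\Vert_{L^2(\Ga_d)}\ls T^{1/2}$, hence $\Vert w_t\Vert_{L^1_xL^2_t(\Ga_d)}\ls T$. So (\ref{F0}) and (\ref{duh}) give
$$
\Vert u^\pm\Vert_{L^\infty_xL^2_t(\Ga_1)}\ls T^{-1/4}+T/\lam\ls\lam^{-1/5}.
$$
Since $\chi=1$ on the rectangle, (\ref{u}) completes the proof.
\end{proof}

\subsection{Weighted estimate for free waves}

From now on we assume {\bf H}$(p)$. We prove the bound of {\bf H}$(p+1/4)$ at a large frequency $\lam_*$. Put $T=\lam_*^{p+1/4}$, and choose dyadic numbers
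$$
\Lambda_0\approx T^{1/(p+1/3)},\qquad\Lambda\approx T^{1/(p+3/10)}.
$$
The ratios $\Lambda/\Lambda_0$ and $\lam_*/\Lambda$ are comparable to positive powers of $T$.

Let $\cW$ be the set of measurable functions $\omega:\R^2\to[0,1]$ such that
$$
\Vert\omega\,S^\pm_\nu\vp_0\Vert_{L^2(\R^2)}\le\Vert\vp_0\Vert_{L^2(\R)}
$$
for all $\vp_0$, both signs and all dyadic $\nu\ge\Lambda$. This set is invariant under translations and contains the indicator of every unit strip $x_1\le x\le x_1+1$. Define
$$
\Vert u\Vert_\cK=\sup_{\omega\in\cW}\Vert\omega u\Vert_{L^2},\qquad\Vert F\Vert_{\cK'}=\sup_{\Vert u\Vert_\cK\le1}\iint|Fu| .
$$
Both norms are translation invariant and monotone in the modulus of the function. We write $\Vert u\Vert_{\cK(\Ga)}=\Vert\one_\Ga u\Vert_\cK$, and similarly for $\cK'$.

\begin{lemma}\label{ret}
If $\lam\ge\Lambda$ and $F$ is supported in $\Ga_{d+1}$, then
$$
\Vert\cG F\Vert_{\cK(\Ga_d)}\le\Vert F\Vert_{L^1_xL^2_t},\qquad\Vert\cG F\Vert_{\cK(\Ga_d)}\ls\log T\,\Vert F\Vert_{\cK'} .
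$$
\end{lemma}

\begin{proof}
The first bound is Minkowski's inequality. By duality, the second follows if $\omega_1\cG\omega_2$ has norm $O(\log T)$ in $L^2$ of a strip of width $O(T)$, for all $\omega_1,\omega_2\in\cW$.

We use the Rademacher--Menshov decomposition. Bisect the $x$-interval repeatedly, down to length one. A pair $x<y$ either lies in one unit interval, or lies in the left and right halves of exactly one of the bisected intervals. The pairs of the first kind give an operator of norm at most $1$. Each bisected interval gives a composition of two operators of norm at most $1$, by the definition of $\cW$. The intervals of one generation are disjoint, and there are $O(\log T)$ generations.
\end{proof}

The next lemma says that the solution itself is an admissible weight.

\begin{lemma}\label{kato}
For each fixed $d$ and all large $R$ and $T$, we have $c|w|\one_{\Ga_d}\in\cW$, where $c>0$ is independent of $T$ and of the rectangle.
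\end{lemma}

\begin{proof}
Fix $\nu\ge\Lambda$ and a sign. Let $\kappa_d$ be the supremum of $\iint_{\Ga_d}w^2|\vp|^2$ over all $\vp=S^\pm_\nu\vp_0$ with $\Vert\vp_0\Vert_{L^2}\le1$. This family of waves is translation invariant. Clearly $\kappa_d\ls T$, and we must show that $\kappa_d\ls1$.

{\it Step i)} We have $(\partial_x\mp\partial_t)\vp=\pm i\beta(D)\vp$, where $\beta$ is the real symbol $k(\tau)-\tau$, cut off to $|\tau|\approx\nu$. It has order $-1$, so its kernel satisfies $\int|t\check\beta(t)|\,dt\ls\nu^{-2}$.

Let $0\le\vartheta\le1$ be a cutoff which equals $1$ on $\Ga_d$, is supported in $\Ga_{d+1}$, and has bounded gradient. Put $g=\vartheta\,(A_x\pm A_t)$. Integrating $(\partial_x\mp\partial_t)(g|\vp|^2)$ over the plane, we obtain
$$
\Big|\iint|\vp|^2(\partial_x\mp\partial_t)g\Big|=\Big|\iint\bar\vp\,\big(g\beta(D)-\beta(D)g\big)\vp\Big|\ls\nu^{-2}\sup_\vp\iint|g_t|\,|\vp|^2 .
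$$
For the last bound, write $g(x,t)-g(x,t')$ as an integral of $g_t$ and apply the Cauchy--Schwarz inequality to two translates of $\vp$.

By (\ref{A1}), the function $A_x\pm A_t$ is bounded, its $t$-derivative is $O(|Y|^2)$, and
$$
(\partial_x\mp\partial_t)(A_x\pm A_t)=2U(\psi)\ge w^2/2\qquad\text{on }\Ga_{d+1}.
$$
By Plancherel's theorem, $\vp$ is bounded in $L^2$ on every line $x={\rm const}$. The same is true on every line of slope $dt/dx=\pm2$, because $k'\le3/2$. Hence $\iint|\nabla\vartheta||\vp|^2\ls1$, and
\begin{equation}\label{ka}
\kappa_d\ls1+\nu^{-2}\sup_\vp\iint_{\Ga_{d+1}}|Y|^2|\vp|^2 .
\end{equation}

{\it Step ii)} Split $Y=P_{\le\Lambda_0}Y+Y^\sharp$. By (\ref{low}), the first part contributes at most $C\Lambda_0^2\kappa_{d+2}$ to the integral in (\ref{ka}).

For dyadic $\mu>\Lambda_0$, the intersection of $\Ga_{d+1}$ with a unit strip is covered by $O(T\Lambda_0^{-p})$ rectangles to which {\bf H}$(p)$ applies at frequency $\mu$. Summing over $\mu$, we find that the integral of $|Y^\sharp|^2$ over this intersection is $O(T\Lambda_0^{-3p/2})$.

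Next, $\Vert\vp(x',\cdot)\Vert_{L^\infty}\ls\Vert\vp(x,\cdot)\Vert_{L^\infty}$ for $|x-x'|\le1$, since $\exp(iy\beta(D))$ is uniformly bounded in $L^\infty$ for $|y|\le1$. Therefore (\ref{str}) gives
$$
\iint_{\Ga_{d+1}}|Y^\sharp|^2|\vp|^2\ls T\Lambda_0^{-3p/2}\,T^{1/2}\Vert\vp\Vert^2_{L^4_xL^\infty_t}\ls\Lambda_0^{1/2}\nu^{3/2}\le\nu^2 .
$$
Thus $\kappa_d\ls1+(\Lambda_0/\Lambda)^2\kappa_{d+2}$. A bounded number of iterations, followed by the trivial bound, gives $\kappa_d\ls1$.
\end{proof}

By translation invariance the lemma implies that
\begin{equation}\label{mult}
\Vert\tilde wu\Vert_{L^2(\Ga_d)}\ls\Vert u\Vert_{\cK(\Ga_d)},\qquad\Vert\tilde wu\Vert_{\cK'(\Ga_d)}\ls\Vert u\Vert_{L^2(\Ga_d)},
\end{equation}
where $\tilde w$ is any translate of $w$ by a vector of length at most one, or any average $\av w_\nu$.

\subsection{Normal form}

The bounds (\ref{mult}) control cubic terms, so we remove the quadratic term from (\ref{u}). Let $[g,h]$ be the bilinear multiplier in $t$ with symbol $1/\Delta$, where
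$$
\Delta(\tau_1,\tau_2)=4(\tau_1^2+\tau_1\tau_2+\tau_2^2)-3 .
$$
We use it only under $P_\lam$ with large $\lam$, and then $\Delta$ does not vanish. Namely,
\begin{equation}\label{LP}
P_\lam[g,h]=P_\lam\sum_{\nu\ge\lam/8}\big([P_\nu g,P_{\le\nu}h]+[P_{\le\nu/2}\,g,P_\nu h]\big).
\end{equation}
On the frequency support of each summand $[g_1,h_1]$, the function $1/\Delta$ is a symbol of order $-2$ at scale $\nu$. Hence
\begin{equation}\label{bil}
|[g_1,h_1]|\ls\nu^{-2}\av{g_1}_\nu\av{h_1}_\nu .
\end{equation}
Define
$$
G_0=P_\lam\big(2[Dw,Dw]+[w,w]-2[w_x,w_x]\big),\qquad G_1=P_\lam\big(4D[Dw,w_x]-2[w,w_x]\big).
$$
Put $\xi_j=\tau_j^2-1$ and $q=2\tau_1\tau_2+1$. Then
$$
\Delta=q^2-4\xi_1\xi_2,\qquad k^2(\tau_1+\tau_2)=q+\xi_1+\xi_2 .
$$
In this notation $G_0$ has the symbol $q/\Delta$ on $(w,w)$ and $-2/\Delta$ on $(w_x,w_x)$, while $G_1$ has the symbol $2(q+2\xi_1)/\Delta$ on $(w,w_x)$. We differentiate, substitute $w_{xx}=-(D^2-1)w+f$, and symmetrize the symbols. This gives
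$$
\partial_xG_0=G_1-4P_\lam[w_x,f],\qquad\partial_xG_1=P_\lam w^2-k^2G_0+P_\lam\big(4D[Dw,f]-2[w,f]\big).
$$
To justify the computation, perform it for $P_{\le\mu}w$ and $P_{\le\mu}f$ and let $\mu\to\infty$. The series (\ref{LP}) converge uniformly by (\ref{low}) and (\ref{bil}).

With $G^\pm=G_1\pm ikG_0$, equation (\ref{u}) becomes
\begin{equation}\label{nf}
(\partial_x\mp ik)(u^\pm-\alpha\chi G^\pm)=P_\lam F_0+\chi P_\lam f_3-\alpha\chi Z^\pm-\alpha\chi'G^\pm ,
\end{equation}
where
$$
Z^\pm=P_\lam\big(4D[Dw,f]-2[w,f]\mp4ik[w_x,f]\big).
$$
By (\ref{low}), (\ref{LP}) and (\ref{bil}),
\begin{align}
|G^\pm|&\ls\lam\sum_{\nu\ge\lam/8}\nu^{-3/2}\av{P_\nu Y}_\lam,\label{Gb}\\
|Z^\pm|&\ls\lam\sum_{\nu\ge\lam/8}\Big\langle\nu^{-2}\av{w^2}_\nu\av{P_\nu Y}_\nu+\nu^{-1}\av w_\nu\av{P_\nu f}_\nu\Big\rangle_\lam .\label{Zb}
\end{align}

\subsection{Majorants}

Define
$$
m(\lam,d)=\sup_{\nu\ge\lam}\Vert\chi P_\nu Y\Vert_{\cK(\Ga_d)} .
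$$
By (\ref{trace}), $m(\lam,d)\ls T$.

\begin{lemma}\label{maj}
For fixed $d$ and $\ve\in(0,1/2]$, and all $\lam\ge\Lambda$,
\begin{equation}\label{it}
m(\lam,d)\ls T^{-1/4}+\lam^{-1/4}\,m(\lam^{1-\ve},d+10).
\end{equation}
\end{lemma}

\begin{proof}
Write $m=m(\lam^{1-\ve},d+10)$. The right-hand side of (\ref{it}) decreases in $\lam$. So it suffices to estimate $\chi P_\lam Y$ for one dyadic $\lam\ge\Lambda$.

{\it Step i)} By (\ref{Gb}),
$$
\Vert\chi G^\pm\Vert_{\cK(\Ga_{d+2})}\ls\lam^{-1/2}m .
$$
By the choice of $\chi_0$ we have $|\chi'|\ls\ell^{-1}(\lam^{1/8}\chi+\lam^{-n})$ for every $n$. The support of $\chi'$ is covered by $O(\ell)$ unit strips. Hence
$$
\Vert\chi'G^\pm\Vert_{L^1_xL^2_t(\Ga_{d+2})}\ls\lam^{-3/8}m .
$$

{\it Step ii)} Split $w=w^\flat+w^\sharp$, where $w^\flat=P_{\le\lam'}w$ and $\lam'$ is the least dyadic number not smaller than $\lam^{1-\ve}$. Since $|P_\mu w|\ls\mu^{-1}\av{P_\mu w_t}_\mu$,
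$$
\Vert\chi w^\sharp\Vert_{\cK(\Ga_{d+7})}\ls\lam^{\ve-1}m\le\lam^{-1/2}m .
$$
On $\Ga_{d+9}$ the values of $w^\flat$ lie in an interval where $f$ is $C^\infty$, and $|\partial_t^jw^\flat|\ls(\lam')^j$. So for $\nu\ge\lam/8$ the functions $P_\nu f(w^\flat)$ and $P_\nu f_3(w^\flat)$ are $O((\lam'/\nu)^n)$ on $\Ga_{d+7}$ for every $n$, and are negligible. Therefore on $\Ga_{d+7}$
$$
|P_\nu f|\ls\big\langle(|w|+|w^\flat|)\,w^\sharp\big\rangle_\nu,\qquad|P_\lam f_3|\ls\big\langle(|w|+|w^\flat|)^2w^\sharp\big\rangle_\lam .
$$
Now (\ref{mult}) gives
$$
\Vert\chi P_\nu f\Vert_{L^2(\Ga_{d+5})}+\Vert\chi P_\lam f_3\Vert_{\cK'(\Ga_{d+2})}\ls\lam^{-1/2}m .
$$
Using (\ref{mult}) again in (\ref{Zb}), we obtain
$$
\Vert\chi Z^\pm\Vert_{\cK'(\Ga_{d+2})}\ls\lam\sum_{\nu\ge\lam/8}\big(\nu^{-2}+\nu^{-1}\lam^{-1/2}\big)m\ls\lam^{-1/2}m .
$$

{\it Step iii)} Apply (\ref{duh}) and Lemma \ref{ret} to equation (\ref{nf}). With (\ref{F0}) and the bounds above,
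$$
\Vert u^\pm\Vert_{\cK(\Ga_{d+1})}\ls T^{-1/4}+(\lam^{-3/8}+\lam^{-1/2}\log T)\,m .
$$
Then (\ref{it}) follows from (\ref{u}) and (\ref{F0}).
\end{proof}

Choose an integer $J$, depending only on $p$, such that $\Lambda^{-J/4}T\le T^{-1/4}$. Then choose $\ve$, depending only on $p$, such that $\lam_*^{(1-\ve)^J}\ge\Lambda$ for large $\lam_*$. After $J$ iterations of (\ref{it}) we get
$$
m(\lam_*,0)\ls T^{-1/4}=\lam_*^{-(p+1/4)/4}.
$$
The rectangle $[x_0,x_0+1]\times I$ lies in $\Ga_0$ and in a unit strip, and $\chi=1$ on it. This proves {\bf H}$(p+1/4)$, and hence Proposition \ref{smooth}.

\begin{cor}\label{reg}
In the setting of Proposition \ref{smooth}, if $U\in W^{K+1,\infty}_\loc(\R)$, then $\psi\in W^{K+1,\infty}_\loc(\R^2)$. In particular, nonradiating solutions are $C^\infty$ when $U\in\cU$.
\end{cor}

\begin{proof}
The Cauchy data of $\psi$ on the segment $x=L$, $|t|<2(L-R)$ are of class $C^{K+1}$ if $R$ is large. For large $L$, the characteristic triangle to the left of this segment contains any given compact set. The integral in (\ref{dal}) gains one derivative in the scale $W^{j,\infty}$, so the claim follows by induction on $j$.
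\end{proof}

\section{Emission of singularities}\label{s6}

Let $K\ge5$ be odd, and let $O\subset\R$ be a bounded open set with $\overline O\cap\cV=\emptyset$. Choose a dense sequence $c_i$ in $O$, and a cutoff $0\le\vartheta\in C_0^\infty(\R\setminus\cV)$ equal to $1$ near $\overline O$. Put
\begin{equation}\label{gO}
g_O(y)=\vartheta(y)\sum_{i\ge1}2^{-i}(y-c_i)_+^{K+1}.
\end{equation}
Then $0\le g_O\in W^{K+1,\infty}$. The distribution $g_O^{(K+2)}$ is the sum of a bounded function and of the positive measure $(K+1)!\sum2^{-i}\delta_{c_i}$.

\begin{pro}\label{emis}
Let $U=U_0+\delta g_O$ with $U_0\in\cU$ and $\delta>0$, and let $\psi$ be nonradiating at rest. Then $|\psi_t|\le|\psi_x|$ at every point where $\psi\in O$.
\end{pro}

\begin{proof}
By Corollary \ref{reg}, $\psi\in W^{K+1,\infty}_\loc$.

{\it Step i)} We claim that on each level $\psi=c_i$ the derivatives $\psi_r$ and $\psi_s$ can vanish only simultaneously. By symmetry it suffices to exclude a point $(r_0,s_0)$ with
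$$
\psi=c_i,\qquad\psi_r\ne0,\qquad\psi_s=0 .
$$
Regard $\psi$ as a function of $(r,s)$. For large $L$ and $|r-r_0|\le1$, the points $(r,\pm L)$ lie in the far wedges. By (\ref{null}) and Proposition \ref{smooth}, the function
$$
J(r)=\int_{-L}^LU'(\psi(r,s))\,ds=\psi_r(r,L)-\psi_r(r,-L)
$$
is of class $C^{K+1}$.

Let $\phi_\ve\ge0$ be a mollifier, and define $J_\ve$ by the same integral with $U'*\phi_\ve$ in place of $U'$. The derivatives of $U'*\phi_\ve$ up to order $K$ are locally bounded uniformly in $\ve$. Since $K+1$ is even, the chain rule gives
$$
J_\ve^{(K+1)}(r)\ge c\int_{-L}^L\phi_\ve(\psi-c_i)\,\psi_r^{K+1}\,ds-C
$$
with $c>0$ and $C$ independent of $\ve$. The integrand is nonnegative.

Near $(r_0,s_0)$ the level set is a curve $r=r(s)$ with $r'(s_0)=0$. Multiply the last inequality by a test function $h(r)\ge0$, integrate, and let $\ve\to0$. Since $J_\ve\to J$ uniformly, for some $\delta_0>0$ we obtain
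$$
\int_{|s-s_0|<\delta_0}h(r(s))\,ds\le C\int h(r)\,dr .
$$
Hence the set $\{|s-s_0|<\delta_0:\ |r(s)-r_0|<\theta\}$ has measure $O(\theta)$ as $\theta\to0$. This contradicts $r'(s_0)=0$.

{\it Step ii)} Suppose that $\psi\in O$ and $\psi_r\psi_s=\psi_x^2-\psi_t^2<0$ in an open disc $B$ with centre $(x_0,t_0)$ and radius less than one. Then $\psi(B)$ is an open interval. By (\ref{far}), the set
$$
Q=\{(x,t):\ \psi(x,t)\in\overline O,\quad|t-t_0|\le|x-x_0|+2\}
$$
is compact. By Sard's theorem, the values of $\psi$ at its critical points in $Q$ form a closed null set. So some $c_i\in\psi(B)$ is not such a value.

Consider the maximal arc of $\{\psi=c_i,\ \psi_r\psi_s<0\}$ through a point of $B$. It is a graph $t=t(x)$ with $|t'(x)|<1$. Hence it lies in $Q$ and has an endpoint in $Q$. At this endpoint $\psi=c_i$, $\nabla\psi\ne0$, and $\psi_r\psi_s=0$ by maximality. This contradicts Step i).
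\end{proof}

\section{Liouville type theorem}\label{s7}

\begin{pro}\label{liou}
Let $U\in\cU$, let $\psi$ be nonradiating at rest, and let $|\psi_t|\le|\psi_x|$ everywhere. Then $\psi$ does not depend on $t$.
\end{pro}

\begin{proof}
The solution is smooth by Corollary \ref{reg}. We use $w$, $f$ and $W_R$ from Section \ref{s5}, so that $w_{rs}=U'(\psi)=w+f$. For $0<\ve\le1/2$, by (\ref{far}) there is a wedge $W^\ve=\{x\ge R_\ve+\ve|t|\}$ in which $U'(\psi)$ has the sign of $w$ and $|U'(\psi)|\ge(1-\ve)^2|w|$. With each point $(r,s)$, this wedge contains the quadrant $\{r'\ge r,\ s'\ge s\}$, and $w\to0$ at infinity in the quadrant. Put
$$
\cT g(r,s)=\int_r^\infty\!\!\int_s^\infty g\,ds'dr' .
$$
Since $x=r+s$, we have $\cT\exp(-\beta x)=\beta^{-2}\exp(-\beta x)$ for $\beta>0$.

{\it Step i)} We have $w_rw_s\ge0$. So for a smooth convex function $\Phi$,
$$
\partial_r\partial_s\Phi(w)\ge\Phi'(w)U'(\psi).
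$$
Integrate over a rectangle in $(r,s)$, let $\Phi(w)\to|w|$, and then let the rectangle exhaust a quadrant in $W^\ve$. This gives $\cT|U'(\psi)|\le|w|$. Integration of the equation itself then gives $w=\cT U'(\psi)$. Hence $|\cT U'(\psi)|=\cT|U'(\psi)|$, and $w$ does not change sign in any such quadrant. Moreover, $|w|$ is nonincreasing in $r$ and in $s$, and
$$
|w|\ge(1-\ve)^2\,\cT|w|\qquad\text{in }W^\ve .
$$

{\it Step ii)} Iterate the last inequality $j$ times and use the monotonicity. For $(x,t)\in W^\ve$ and $h>0$,
$$
|w(x,t)|\ge\Big(\frac{((1-\ve)h/2)^j}{j!}\Big)^2|w(x+h,t)| .
$$
For $j=\lfloor(1-\ve)h/2\rfloor$ the factor is at least $c(1+h)^{-1}\exp((1-\ve)h)$, by Stirling's formula. Fix a large $R$. In $W_R$ we have $|t|\le2x$, and $\ve$ is arbitrary. Therefore
\begin{equation}\label{exp}
|w|\le C_\ve\exp(-(1-\ve)x)\quad\text{in }W_R,\qquad\text{for every }\ve>0 .
\end{equation}

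{\it Step iii)} By (\ref{exp}), $|f|\ls\exp(-3x/2)$ in $W_R$. So the series $\sum_{j\ge1}\cT^jf$ converges and obeys the same bound. Since $w=\cT w+\cT f$,
$$
w^0:=w-\sum_{j\ge1}\cT^jf=\lim_{j\to\infty}\cT^jw,\qquad w^0=\cT w^0 .
$$
Consider a quadrant in $W_R$, and assume for definiteness that $w\ge0$ there. Then $w^0\ge0$, and $w^0=\cT^nw^0$ for all $n$. Hence $(-\partial_r)^i(-\partial_s)^jw^0\ge0$ for all $i$ and $j$. By Bernstein's theorem in two variables \cite[Theorem 4.2.1]{Bo}, a function with this property is the Laplace transform of a unique positive measure:
$$
w^0=\int_{[0,\infty)^2}\exp(-\xi_1r-\xi_2s)\,d\mu(\xi).
$$
The equation $w^0_{rs}=w^0$ forces $\xi_1\xi_2=1$ on the support of $\mu$. The bound (\ref{exp}) holds for $w^0$, and it forces $\xi_1,\xi_2\ge1$. Hence $w^0=c\exp(-x)$. Any two quadrants overlap, so $c$ is the same throughout $W_R$.

{\it Step iv)} For $|h|\le1$ put $w^h(x,t)=w(x,t+h)$. In $W_{R'}$ with $R'\ge R+1$,
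$$
w^h-w=\sum_{j\ge1}\cT^j\big(f(w^h)-f(w)\big).
$$
By (\ref{exp}), the number $M=\sup_{W_{R'}}\exp(3x/4)|w^h-w|$ is finite and satisfies $M\le C\exp(-3R'/4)M$. So $w^h=w$ in $W_{R'}$ for large $R'$. Formula (\ref{dal}) and Gronwall's inequality extend this equality to the triangles used in Corollary \ref{reg}, and hence to the whole plane.
\end{proof}

\section{Generic potentials}\label{s8}

Here we prove Theorem \ref{rigid}. Let $\cB_n$ be the set of potentials satisfying Condition {\bf U} which admit a nonradiating solution at rest with
\begin{equation}\label{Bn}
E\le n,\qquad\max_{0\le t\le1}|\psi(0,t)-\psi(0,0)|\ge1/n .
\end{equation}
Suppose that $U$ belongs to no $\cB_n$. By translation invariance, all its nonradiating solutions at rest are static. By Lorentz invariance, all its nonradiating solutions are vacua or solitons.

By (\ref{hol}) and Lemma \ref{comp}, the set $\cB_n$ is closed under $C^4_\loc$ convergence among the potentials satisfying Condition {\bf U}. A class $\cU_0$ is a Baire space. So it remains to show that $\cB_n\cap\cU_0$ has no interior point in $\cU_0$.

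Suppose that $U_0$ is an interior point. Then there exist an odd $K\ge5$ and $\delta>0$ such that $U_0+g\in\cB_n$ whenever
$$
0\le g\in C_0^\infty(\R\setminus\cV),\qquad\Vert g\Vert_{C^K}<\delta .
$$
By mollification and the closedness of $\cB_n$, this remains true for $g\in C_0^K(\R\setminus\cV)$. For large $j$ put
$$
O_j=\{y:\ |y|<j,\ {\rm dist}(y,\cV)>1/j\},\qquad U_j=U_0+\delta_jg_{O_j},
$$
where $g_{O_j}$ is given by (\ref{gO}) and $\delta_j>0$ is so small that $\Vert\delta_jg_{O_j}\Vert_{C^K}<\delta/j$. Then $U_j\in\cB_n$. Let $\psi_j$ be a corresponding solution satisfying (\ref{Bn}). By Proposition \ref{emis},
$$
|\partial_t\psi_j|\le|\partial_x\psi_j|\qquad\text{wherever }\psi_j\in O_j .
$$
By Lemma \ref{comp}, a subsequence converges to a nonradiating solution $\psi$ at rest for $U_0$, which also satisfies (\ref{Bn}). The convergence is locally uniform and strong in $H^1_\loc\oplus L^2_\loc$. So $|\psi_t|\le|\psi_x|$ almost everywhere on $\{\psi\notin\cV\}$. On $\{\psi\in\cV\}$ the gradient vanishes almost everywhere. Since $\psi$ is smooth, the inequality holds everywhere.

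By Proposition \ref{liou}, $\psi$ is static. This contradicts (\ref{Bn}) and proves Theorem \ref{rigid}.

\section{Soliton asymptotics}\label{s9}

We prove the conclusion of Theorem \ref{main} for every potential whose nonradiating solutions are vacua or solitons. By Theorem \ref{omega}, any solution $\psi$ then has the following property.
\medskip\\
$(*)$ {\it For any $x_n\in\R$ and $t_n\to\infty$, a subsequence of $\psi(x_n+\cdot,t_n+\cdot)$ converges locally uniformly to a vacuum or to a soliton (\ref{sol}). In the second case $x_n/t_n$ tends to the velocity of the soliton.}
\medskip

{\it Step i) Number of kinks.} Let $\Sigma$ consist of one point between each pair of adjacent vacua. We normalize the kinks by $H(0)\in\Sigma$, which leaves finitely many of them. Put
$$
X(t)=\{x:\ \psi(x,t)\in\Sigma\}.
$$
A soliton takes a value in $\Sigma$ at exactly one point at each time, and it is strictly monotone in $x$. So $(*)$ has two consequences for large $t$. First, the distance between two points of $X(t)$ is either at most $\delta(t)$ or at least $1/\delta(t)$, where $\delta(t)\to0$. Second, if $x\in X(t)$ and $|t'-t|\le1$, then $X(t')$ meets $[x-2,x+2]$.

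Thus the compact set $X(t)$ consists of finitely many groups of vanishing diameter, whose mutual distances tend to infinity. Their number $N$ is eventually constant. Choose a point $y_j(t)$ in the $j$-th group from the left. Then $|y_j(t')-y_j(t)|\le3$ for $|t'-t|\le1$. By $(*)$, the normalized kink which describes $\psi$ near $y_j(t)$ is the same at the times $t$ and $t'$. So it is eventually a fixed kink $H_j$.

Between consecutive groups, and on the two outer half-lines, $\psi$ stays in one component of $\R\setminus\Sigma$. Each component contains exactly one vacuum. Hence $H_j$ joins $a_{j-1}$ to $a_j$ for a chain of vacua with $a_0=a_-$ and $a_N=a_+$.

{\it Step ii) Velocities.} Let $v$ be a limit point of $y_j(t)/t$. By $(*)$ we have $|v|<1$. By $(*)$ and (\ref{av}), the monotone function $\partial_yA_\infty(y,1)$ has a jump at $v$ which is at least the energy of $H_j$. There are finitely many such jumps. The set of limit points is connected, because $y_j(t')/t'-y_j(t)/t\to0$ for $|t'-t|\le1$. Hence $y_j(t)/t$ converges to some $v_j\in(-1,1)$, and $v_1\le\dots\le v_N$.

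Now $(*)$ gives
$$
\psi(y_j(t)+x,t+\theta)\to H_j(\ga_j(x-v_j\theta)),\qquad t\to\infty,
$$
locally uniformly in $(x,\theta)$. In particular, $y_j(t+\theta)-y_j(t)\to v_j\theta$ uniformly for $|\theta|\le1$. Interpolate $y_j$ linearly between the integers and convolve with a fixed even mollifier. The resulting smooth function $q_j$ satisfies $q_j-y_j\to0$ and $\dot q_j\to v_j$. This proves i).

{\it Step iii) Remainder.} Define $\rho$ by (\ref{S}), and take any $x_n$ and $t_n\to\infty$. We pass to a subsequence as in $(*)$, along which each $x_n-q_j(t_n)$ has a finite or infinite limit.

If one of these limits is finite, then $\psi$ and the sum in (\ref{S}) converge near $(x_n,t_n)$ to the same soliton. If all are infinite, the limit of $\psi$ cannot be a soliton, since that would produce points of $X(t_n)$ at bounded distance from $x_n$. So it is a vacuum. By Step i), it is the vacuum to which the sum in (\ref{S}) converges.

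In both cases $\rho(x_n,t_n)\to0$. Hence $\Vert\rho(\cdot,t)\Vert_{L^\infty}\to0$. If $|x_n|\le ct_n$ with $c<1$, the convergence also holds in $H^1_\loc\oplus L^2_\loc$ by Theorem \ref{omega}. This proves iii).

Finally, $\rho_t$ and $\rho_x$ are bounded in $L^2$ by energy conservation. Outside fixed neighbourhoods of the points $q_j(t)$, the field is close to the corresponding vacuum $a_j$, and $(\psi-a_j)^2\ls U(\psi)$. So $\rho$ is bounded in $L^2$, and ii) follows by interpolation. Together with Theorem \ref{rigid}, this proves Theorem \ref{main}.

\appendix
\section{Virial type estimate}

Here we prove Lemma \ref{vir}. If $M_0$ is small, then $\psi$ stays near one vacuum $a$ in the rectangle $|x|\le2\ell$, $|t|\le2T$. For $w=\psi-a$ we have there
$$
|w|\ls M^{1/2},\qquad\int_{|x|\le2\ell}(w^2+w_x^2)\,dx\ls M .
$$
Write $U'(\psi)=m^2w+f$ with $f=O(w^2)$, and put
$$
I=\iint\eta^2w_x^2,\qquad J=\iint\eta^2w^4,\qquad\delta=TM\ell^{-2}.
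$$
By the equation,
$$
A_{tt}=w_x^2+\tfrac14(\partial_t^2-\partial_x^2)(w^2)+\tfrac12wU'(\psi)-U(\psi).
$$
The last two terms add up to $\frac1{12}U'''(a)w^3+O(w^4)$. Integrating by parts, we get
\begin{equation}\label{a1}
\iint\eta^2A_{tt}\ge I-C\Big|\iint\eta^2w^3\Big|-C(J+\delta).
\end{equation}

{\it Step i)} The cubic term almost changes sign after the half period $h=\pi/m$. We assume that $\ell_0\ge h$, and write $w^\theta(x,t)=w(x,t+\theta)$. Two integrations by parts in $\theta$ give
$$
w+w^h=\frac1m\int_0^h\sin(m\theta)\,(w_{tt}+m^2w)^\theta\,d\theta=\frac1m\int_0^h\sin(m\theta)\,(w_{xx}-f)^\theta\,d\theta .
$$
Multiply by $\eta^2\big(w^2-ww^h+(w^h)^2\big)$, and integrate by parts once in $x$. We obtain
$$
\Big|\iint\eta^2\big(w^3+(w^h)^3\big)\Big|\ls\sup_{0\le\theta\le h}\iint\eta^2\big[M^{1/2}(w_x^\theta)^2+(w^\theta)^4\big]+\delta\ls M^{1/2}I+J+\delta .
$$
The last step uses $\eta^2(x,t-\theta)\le2\eta^2(x,t)+C\ell^{-2}$. Also,
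$$
|\eta^2(x,t)-\eta^2(x,t-h)|\,|w|^3\ls(\eta\ell^{-1}+\ell^{-2})|w|^3\ls\eta^2w^4+\ell^{-2}w^2 .
$$
So the integrals of $\eta^2w^3$ and of $\eta^2(w^h)^3$ differ by $O(J+\delta)$. Hence
\begin{equation}\label{a2}
\Big|\iint\eta^2w^3\Big|\ls M^{1/2}I+J+\delta .
\end{equation}

{\it Step ii)} At each time,
$$
\int\eta^2w^4dx\ls M\Vert\eta w\Vert_{L^\infty}^2\ls M\Vert\eta w\Vert_{L^2}\Vert(\eta w)_x\Vert_{L^2}\ls M^{3/2}\Vert\eta w_x\Vert_{L^2}+M^2/\ell .
$$
Since $M^2/\ell\le M^3+M\ell^{-2}$, it follows that for every $\ve>0$
\begin{equation}\label{a3}
J\le\ve I+C_\ve(TM^3+\delta).
\end{equation}
For small $\ve$ and $M_0$, the bounds (\ref{a1})--(\ref{a3}) give (\ref{vi}).

\end{document}
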